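# Bogoliubov theory and the Wu correction for trapped bosons with hard cores

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ trapped bosons in the Gross–Pitaevskii regime with an arbitrary repulsive, radial, finite-range interaction, including hard spheres. We determine the ground state energy up to $O(1/N)$, including the term of order $(\log N)/N$, and the excitation energies up to $O(N^{-1/2})$. The first step is a universality theorem: two interactions with the same scattering length have the same low eigenvalues up to $O(1/N)$. The second is a construction of quasimodes for one smooth interaction.

## 1. Results

Consider, on symmetric functions on $\mathbb R^{3N}$,
$$H_N=\sum_{i}\big(-\Delta_i+U(x_i)\big)+\sum_{i<j}N^2V(N(x_i-x_j)).$$
We assume:

* **(U)** $0\le U\in C^1$, $U\to\infty$ at infinity, $|\nabla U(x)|\le Ce^{C|x|}$, and $U(x+y)\le C(U(x)+C)(U(y)+C)$.
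* **(V)** $V:\mathbb R^3\to[0,\infty]$ is measurable, radial and compactly supported, with scattering length $a>0$.

Here $8\pi a=\inf\int(2|\nabla f|^2+Vf^2)$ over functions $f\to1$. The operator $H_N$ is defined by its quadratic form on the $H^1$ functions of finite potential energy. Its eigenvalues are $\lambda_0\le\lambda_1\le\dots$, counted with multiplicity.

Put $g=8\pi a$. Let $\varphi>0$ be the normalized minimizer of $\int(|\nabla\varphi|^2+U\varphi^2+\frac g2\varphi^4)$, and $e_{\rm GP}$ the minimum. Set
$$I_k=\int\varphi^k,\qquad \mu=e_{\rm GP}+\tfrac g2I_4,\qquad H_{\rm GP}=-\Delta+U+g\varphi^2-\mu,$$
$$E=\big(H_{\rm GP}^{1/2}(H_{\rm GP}+2g\varphi^2)H_{\rm GP}^{1/2}\big)^{1/2}.$$
Let $e_1\le e_2\le\dots$ be the positive eigenvalues of $E$. Let $0=\varepsilon_0<\varepsilon_1\le\dots$ list the finite sums $\sum n_ie_i$, $n_i\in\mathbb N_0$, with multiplicity.

### Previous results

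**In a trap.** For $V\in L^3$, Brennecke, Schlein and Schraven [BSS] proved, for fixed $j$,
$$\lambda_j=Ne_{\rm GP}-4\pi aI_4+E_{\rm Bog}+\varepsilon_j+O(N^{-1/26}).$$
Nam and Triay [NT] treated $V\in L^1$ and more general traps. They obtained the excitation energies below $\zeta\le N^{1/16}$ with error $O(\zeta N^{-1/16})$, and stated the extension to hard spheres as an expectation.

**On the torus.** The spectrum was found in [BBCS], and [RT] covers non-radial integrable potentials. For $V\in L^3$, [COSS] derived the logarithmic term predicted by Wu [Wu], with error $O(\sqrt{\log N}/N)$. For hard spheres, [BCOPS] gives a second order upper bound on $\lambda_0$.

In the thermodynamic limit the Lee–Huang–Yang energy is now known for hard cores [FS, BBCOS]. To my knowledge, neither the Bogoliubov spectrum for hard cores nor the Wu term in a trap has been derived before.

### New results

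Let $\nu=\varphi^2dx$ and $L=\varphi^{-1}H_{\rm GP}\varphi$ on $L^2(\nu)$, and identify $E$ with $\varphi^{-1}E\varphi$. Let $u(x,y)$ be the kernel, with respect to $\nu$, of the operator that vanishes on constants and equals $\frac12(1-L^{-1/2}EL^{-1/2})$ on functions of mean zero.

**Theorem 1.** *Assume (U) and (V). Then*
$$\lambda_0=Ne_{\rm GP}-4\pi aI_4+E_{\rm Bog}-64\pi\Big(\frac{4\pi}3-\sqrt3\Big)a^4I_6\frac{\log N}{N}+O(N^{-1}),\tag{1.1}$$
*where*
$$E_{\rm Bog}=\lim_{\epsilon\to0}\Big[\frac{4\pi a^2I_4}{\epsilon}-\int_{|x-y|>\epsilon}|\nabla_xu(x,y)|^2\,\nu(dx)\nu(dy)\Big].\tag{1.2}$$
*For every fixed $j$,*
$$\lambda_j-\lambda_0=\varepsilon_j+O(N^{-1/2}).\tag{1.3}$$

By uniqueness of the limit, (1.2) is another formula for the constant in [BSS].

**Theorem 2.** *Assume (U), or work on the unit torus with $U=0$. Let $V,V'$ satisfy (V), be supported in the ball $B_R$, and have the same scattering length. If $N$ is large and $\lambda_j(V)-\lambda_0(V)\le\zeta$ with $1\le\zeta\le N^{1/5}$, then*
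$$|\lambda_j(V)-\lambda_j(V')|\le C_{U,R}\,\zeta^{9/2}/N .$$

Theorem 2 also extends two further results to every potential satisfying (V): the growing-threshold estimate of [NT] under (U), and the third order expansion of [COSS] on the torus.

### Quoted results

We use standard elliptic and spectral theory, the bound $\varphi\le C_Ke^{-K|x|}$ for all $K$ [BSS, Lemma A.1], and the following facts.

**(Q1)** [BSS, Theorem 1.1 and §3.3]. For $V\in L^3$ and fixed $j$, $\lambda_j-\lambda_0\to\varepsilon_j$.

**(Q2)** [BSS, Theorem 2.6 and Lemma 2.2]. Let $V\in L^3$, and write the ground state as $\Psi_0=\sum_k\alpha_k\otimes_s\varphi^{\otimes(N-k)}$, with $\alpha_k$ orthogonal to $\varphi$ in each variable. In Fock space, $(\alpha_k)_k=e^{B_N}\xi_N$ with $\langle\xi_N,d\Gamma(-\Delta+U)\xi_N\rangle\le C$. Here
$$B_N=\tfrac12\int\eta_N(x,y)(b_x^*b_y^*-b_xb_y),\qquad b_x=\sqrt{1-\mathcal N/N}\,a_x.$$
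The kernels satisfy $|\eta_N|\le C\varphi(x)\varphi(y)/|x-y|$, and their gradients are locally bounded off the diagonal, uniformly in $N$.

The additional Hilbert–Schmidt hypothesis in [BSS] holds automatically, because the kernel of $(H_{\rm GP}+\mu+1)^{-s}$ is dominated by that of $(1-\Delta)^{-s}$.

**(Q3)** [GLZ, Theorem 3.3 and Proposition 2.4, with decoupling]. Let $x_1,\dots,x_N$ be i.i.d. Let $h$ be bounded, symmetric and *degenerate*, meaning that it has mean zero in each variable. For two variables,
$$\mathbb P\Big(\Big|\sum_{i<j}h(x_i,x_j)\Big|>t\Big)\le C\exp\Big(-c\min\Big\{\frac{t^2}{A_1^2},\frac t{A_1},\Big(\frac t{A_2}\Big)^{2/3},\Big(\frac t{\|h\|_\infty}\Big)^{1/2}\Big\}\Big),$$
where $A_1=N\|h\|_2$ and $A_2=\sqrt N\sup_x\|h(x,\cdot)\|_2$. For three variables and $p<\infty$,
$$\Big\|\sum_{i<j<k}h(x_i,x_j,x_k)\Big\|_p\le C_p\sum_{l=0}^3N^{(3-l)/2}\sup_{x_1,\dots,x_l}\|h(x_1,\dots,x_l,\cdot)\|_2 .$$

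The proofs borrow several classical ideas: the Hoffmann-Ostenhof inequality for marginals [HO], Dyson's nearest-neighbour trial function, Jastrow–Feenberg states, Hoeffding's decomposition, Stein's method, and the diagonalization in [GS].

## 2. Proof of Theorem 2

The notation introduced in this section is local to it. Put $r=R/N$. We first consider bounded radial potentials $v\ge0$ supported in $B_r$. **No constant will depend on $\|v\|_\infty$.** Let $f$ solve $(-2\Delta+v)f=0$ with $f\to1$.

We will move $v$ along a path of constant scattering length, so that $\int\dot vf^2=0$. The Feynman–Hellmann derivative is then small, because on $B_r$ the pair density of an eigenfunction is nearly a multiple of $f^2$.

### 2.1 Two-body estimates

Let
$$\vartheta_\Lambda[v]=\Lambda^2(-2\Delta+v+\Lambda^2)^{-1}1\in(0,1].$$
This function is decreasing in $v$. Outside $B_r$, the maximum principle gives $1-\vartheta_\Lambda\le (r/|z|)e^{-\Lambda(|z|-r)/\sqrt2}$. Differentiating the resolvent in $t$ therefore yields
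$$\int_0^1dt\int v\,\vartheta_\Lambda[tv]^2=\Lambda^2\int(1-\vartheta_\Lambda[v])\le C(r+\Lambda^2r^3).\tag{2.1}$$

Put $\vartheta=\vartheta_{1/r}[v]$ and $\sigma=v\vartheta$. Evaluating $1-\vartheta=(-2\Delta+r^{-2})^{-1}\sigma$ at the origin gives $\int\sigma/|z|\le C$. Since $\sigma$ is radial,
$$|\hat\sigma(p)|\le C\min(r,1/|p|).\tag{2.2}$$
Also $\vartheta\ge\frac12$ on $\partial B_{2r}$. By the maximum principle for $-2\Delta+v+r^{-2}$,
$$0\le n\le K,\quad(-2\Delta+v)n\le K/r^2\ \text{ on }B_{2r}\quad\Longrightarrow\quad n\le2K\vartheta\ \text{ on }B_{2r}.\tag{2.3}$$

### 2.2 Pointwise bounds on marginals

Let $H_n$ be the $n$-particle Hamiltonian with this same $v$. Its ground state energy $E_n$ is the same with or without symmetry. We have $E_n-E_{n-1}\le C$ for $n\le N$.

To see this, multiply the ground state of $H_{n-1}$ by $\chi(x_n)F(\min_{j<n}|x_n-x_j|)$. Here $\chi\in C_c^\infty$ is normalized, and $F$ is $0$ on $[0,r]$, linear on $[r,2r]$, and $1$ beyond. The squared norm is at least $1-CNr^3$. By the ground state representation, the energy above $E_{n-1}$ is at most $C(1+Nr)$.

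Let $\Psi$ be a normalized symmetric eigenfunction with eigenvalue $\lambda\le E_N+2\zeta$. For $k\le4$ define
$$\psi_k(x_1,\dots,x_k)=\|\Psi(x_1,\dots,x_k,\cdot)\|,\qquad D_k(z_2,\dots,z_k)^2=\int\psi_k(x,x+z_2,\dots,x+z_k)^2dx.$$
In the Feynman–Kac formula for $\Psi=e^{t\lambda}e^{-tH_N}\Psi$, drop the interactions between the first $k$ particles and the others. Minkowski's inequality gives
$$\psi_k\le e^{C\zeta t}e^{-tH_k}\psi_k.\tag{2.4}$$
Dropping all remaining potentials and taking $t=1/\zeta$ gives $\|D_k\|_\infty\le C\zeta^{3(k-1)/4}$. Keeping only $v(x_1-x_3)$ gives
$$D_k\le e^{C\zeta t}\|D_k\|_\infty\,\big(e^{-t(-2\Delta+v)}1\big)(z_3).$$
Multiply by $r^{-2}e^{-C\zeta t-t/r^2}$ and integrate in $t$. Since $\zeta r^2\le1$,
$$D_k\le C\zeta^{9/4}\vartheta(z_3),\qquad k=3,4.\tag{2.5}$$

We also need
$$\sup_z\int(1+U(x))^2\psi_2(x,x+z)^2dx\le C\zeta^{7/2}.\tag{2.6}$$
By (U), a mollification $\tilde U$ of $1+U$ is comparable to $1+U$ and satisfies $|\nabla\tilde U|\le C\tilde U$. Testing $H_1\psi$ against $\tilde U\psi$ gives $\|\tilde U\psi\|\le C\|(H_1+1)\psi\|$. Hence (2.4) implies $\|\tilde U\psi_1\|\le C\zeta$. Now use (2.4) with $k=2$, $t=1/\zeta$ and the free heat kernel, which absorbs the ratio $\tilde U(x)/\tilde U(x')\le e^{C|x-x'|}$. This proves (2.6).

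### 2.3 The equation for one pair

Put $z=x_1-x_2$ and $X=(x_1+x_2)/2$. Regard $\Psi(z)$ as a function with values in $L^2(dX\,dx_3\cdots dx_N)$. On the torus, lift $z$ to $\mathbb R^3$; the extra copies of $v$ only improve the upper bounds below. With $v_{ij}=v(x_i-x_j)$,
$$(-2\Delta_z+v+A)\Psi=S,\qquad A=1-\tfrac12\Delta_X+H_{N-2}-E_{N-2}\ge1,$$
$$S=\big(\lambda-E_{N-2}+1-U(x_1)-U(x_2)\big)\Psi-\sum_{j\ge3}(v_{1j}+v_{2j})\Psi .$$
For $\Lambda=1,2,4,\dots$ let $P_\Lambda=1(\Lambda^2\le A<4\Lambda^2)$. We claim
$$\sup_z\|P_\Lambda S(z)\|^2\le M_\Lambda^2:=C\zeta^{9/2}\big(1+N\min(r^2\Lambda^3,\Lambda)\big).\tag{2.7}$$

The first part of $S$ is covered by (2.6). For the second, note that $-\Delta_X$ commutes with $A$ and is at most $2A$. Hence $P_\Lambda\le Ce^{\Delta_X/\Lambda^2}$. Let $\eta$ be the kernel of $e^{\Delta/\Lambda^2}$, and write
$$v_{1j}\Psi=\sigma(x_1-x_j)\,\frac{\Psi}{\vartheta(x_1-x_j)}.$$
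Expand the quadratic form of $\eta$ and apply $2st\le s^2+t^2$ to the two quotients. This gives
$$\Big\|P_\Lambda\sum_jv_{1j}\Psi(z)\Big\|^2\le C\sum_{j,l\ge3}\int\sigma(x_1-x_j)\,(\eta*\sigma)(x_1-x_l)\frac{|\Psi|^2}{\vartheta(x_1-x_j)^2}.$$
By (2.5), the right side is at most $C\zeta^{9/2}\big(N\langle\sigma,\eta*\sigma\rangle+N^2\hat\sigma(0)^2\big)$. Now (2.2) gives (2.7). In particular,
$$\sum_\Lambda M_\Lambda^2/\Lambda^2\le C\zeta^{9/2}.\tag{2.8}$$

Let $\Psi_\Lambda=P_\Lambda\Psi=\int_0^\infty e^{-t(-2\Delta+v)}e^{-tA}P_\Lambda S\,dt$. Then
$$\|\Psi_\Lambda(z)\|\le M_\Lambda\Lambda^{-2}\vartheta_\Lambda(z),\qquad\|(-2\Delta+v)\Psi_\Lambda(z)\|\le5M_\Lambda.\tag{2.9}$$

Suppose $\Lambda\le1/(8r)$. Split $\Psi_\Lambda$ into its spherical mean and a remainder. On $B_{2r}$ the mean equals $fc+e$, where $c$ is a constant vector and $e$ vanishes on $\partial B_{2r}$. Since $f\ge\frac12$ on $\partial B_{2r}$, (2.9) and (2.3) give
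$$\|c\|\le2M_\Lambda/\Lambda^2,\qquad f\le2\vartheta,\qquad\|e\|\le CM_\Lambda r^2\vartheta .$$

Let $n(z)$ be the root mean square norm of the remainder over the sphere of radius $|z|$. Since $\Psi$ is even in $z$, the remainder has angular momenta at least $2$. Kato's inequality gives
$$(-2\Delta+v+12|z|^{-2})n\le5M_\Lambda.$$
On $B_{1/(4\Lambda)}$ the function $4M_\Lambda|z|/\Lambda$ is a supersolution, and it dominates $n$ on the boundary. So it dominates $n$ inside, and (2.3) gives $n\le CM_\Lambda r\Lambda^{-1}\vartheta$ on $B_{2r}$.

Consequently, if $\dot v$ is radial, supported in $B_r$, and $\int\dot vf^2=0$, then
$$\Big|\int\dot v\|\Psi_\Lambda\|^2\Big|\le\frac{CM_\Lambda^2}{\Lambda^2}\begin{cases}r^2\int|\dot v|\vartheta^2,&\Lambda\le1/(8r),\\[2pt] \Lambda^{-2}\int|\dot v|\vartheta_\Lambda^2,&\Lambda>1/(8r).\end{cases}\tag{2.10}$$
The second case is immediate from (2.9).

### 2.4 Interpolation

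Let $v,v'$ be bounded, with equal scattering lengths. The scattering length of $tv+sv'$ is analytic, with positive partial derivatives $\int vf^2/8\pi$ and $\int v'f^2/8\pi$. So it is constant along an analytic path $v_t=tv+s(t)v'$, $0\le t\le1$, with $s$ decreasing from $1$ to $0$. Along this path $\int\dot v_tf_t^2=0$.

Since $v_t\ge tv$ and $v_t\ge s(t)v'$, (2.1) gives
$$\int_0^1dt\int|\dot v_t|\,\vartheta_\Lambda[v_t]^2\le C(r+\Lambda^2r^3).$$
For almost every $t$, we have $\dot\lambda_j=\binom N2\sum_\Lambda\int\dot v_t\|\Psi_\Lambda\|^2$ for a suitable normalized eigenfunction. By (2.10) and (2.8),
$$\int|\dot\lambda_j|\,dt\le CN^2r^3\zeta^{9/2}\le C\zeta^{9/2}/N$$
on any interval where $\lambda_j-\lambda_0\le2\zeta$. The same holds for $\lambda_0$. As $\zeta^{9/2}/N\to0$, continuity shows that the condition persists along the whole path.

For general $V,V'$, take $a_k\uparrow a$ with $a_k<a$. Choose truncations $\min(V,n_k)$ and $\min(V',n_k')$ with scattering length $a_k$. By strict monotonicity of the scattering length for bounded potentials, they increase to $V$ and $V'$ almost everywhere. Monotone convergence of forms and compactness give convergence of each eigenvalue. This proves Theorem 2. ∎

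It remains to prove Theorem 1 for one potential with scattering length $a$.

## 3. The Bogoliubov kernel

### 3.1 Conventions

Let $\beta=\nabla\log\varphi$, so that $L=-\Delta-2\beta\cdot\nabla$. Write $\mathcal L=\sum_iL_i$, summed over the variables present. After division by $\varphi^{\otimes N}$, the Hamiltonian acts on $L^2(\nu^N)$ as
$$H_N=N\mu+\mathcal L-g\sum_i\varphi^2(x_i)+\sum_{i<j}N^2V(N(x_i-x_j)).$$

Let $P_i$ denote integration over $x_i$ against $\nu$. Put $Q_i=1-P_i$, and $h^\circ=Q_1\cdots Q_kh$ for a function $h$ of $k$ points. Fix $\gamma=1/8$ and $\omega(z)=a/|z|$. For two points put $r=|x-y|$ and $\rho=r+1/N$. For three points let $r_-$ and $r_+$ be the smallest and largest distance, and put
$$m=r_-+1/N,\qquad B=r_++1/N.$$

For functions of $x_1,\dots,x_k$, both $F\lesssim F'$ and $F=O(F')$ mean
$$|F|\le C_\delta F'\prod_i\varphi(x_i)^{-\delta}\quad\text{for every }\delta>0,\text{ uniformly in }N.$$
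For example, $e^{C|x|}\lesssim1$. We write $h=O_p(t)$ if $\|h\prod_i\varphi(x_i)^{-\delta}\|_{L^p(\nu^k)}\le Ct$ for some $\delta>0$. This property is preserved by $P_i$ and by multiplication with functions $\lesssim1$.

A *small ball* has centre $x$ and radius $e^{-C(1+|x|)}$, with $C$ large. By the Harnack and Schauder estimates, $\varphi$ varies by a bounded factor on small balls, and $|\beta|+|\nabla\beta|\le Ce^{C|x|}$.

For small $\delta>0$, a direct computation gives
$$L\varphi^{-\delta}\ge\delta(U-\mu)\varphi^{-\delta}\ge\varphi^{-\delta}-C_\delta.\tag{3.1}$$
Hence the Markov semigroup $e^{-tL}$ preserves the bound $\lesssim1$, uniformly in $t$.

Its transition density $p_t(x,y)=\varphi(x)^{-1}e^{-tH_{\rm GP}}(x,y)\varphi(y)$ has mass one. The mean value inequality for subsolutions of the heat equation, applied inside small balls, gives $p_t(x,y)\le C(t^{-3/2}+e^{C|y|})$. By Cauchy–Schwarz,
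$$\|e^{-tL}(\varphi^2h)\|_\infty\le C(1+t^{-3/4})\|h\|_{L^2(\nu)},\qquad F\lesssim1/r\ \Rightarrow\ e^{-t\mathcal L}F\lesssim1+t^{-3/4}.\tag{3.2}$$
For the second bound, treat a small ball around the singularity separately.

### 3.2 Regularity

**Lemma 3.** *The operator $u$ is nonpositive, and $\sup_x\|u(x,\cdot)\|_{L^2(\nu)}<\infty$. The function $w(x,y)=u(x,y)+\omega(x-y)$ satisfies*
$$w\lesssim1,\qquad(\nabla_1-\nabla_2)w\lesssim1,\qquad\nabla w\lesssim r^{-\gamma},\qquad\nabla^2w=O_2(1),$$
$$\mathcal Lw=-Z+g\big(\varphi^2(x)+\varphi^2(y)-I_4\big)+2Y.\tag{3.3}$$
*Here $Z=2(\beta(x)-\beta(y))\cdot\nabla\omega(x-y)$, and*
$$Y(x,y):=\int\nabla_zu(z,x)\cdot\nabla_zu(z,y)\,\nu(dz)=\tfrac g2\varphi^2(x)\,\omega(x-y)+O(r^{-\gamma}).$$
*There are mean-zero functions $\sigma_n$ with $(1-2u)L\sigma_n=e_n\sigma_n$ and $\int\nabla\sigma_n\cdot\nabla\sigma_l\,d\nu=e_n\delta_{nl}$. For each $n$, the functions $\sigma_n,\nabla\sigma_n,L\sigma_n$ are $\lesssim1$, and $\nabla\sigma_n(x)-\nabla\sigma_n(y)\lesssim r^{3/4}$.*

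**Proof.** *Step 1: algebra.* On mean-zero functions, $L\ge c>0$ and $L^2\le E^2\le CL^2$. Hence $M=1-2u=L^{-1/2}EL^{-1/2}$ satisfies $1\le M\le C$, and $MLM=L+2gQ\varphi^2Q$ as forms. Equivalently,
$$Lu+uL-2uLu=-gQ\varphi^2Q.\tag{3.4}$$
For an orthonormal eigenbasis $\chi_n$ of $E$, put $\theta_n=e_n^{-1/2}L^{1/2}\chi_n$ and $\sigma_n=e_n^{1/2}L^{-1/2}\chi_n$. Then
$$M\theta_n=\sigma_n,\qquad L\sigma_n=e_n\theta_n,\qquad(L+e_n)u\theta_n=-gQ\varphi^2\theta_n .$$
The vectors $M^{1/2}\theta_n$ form an orthonormal basis. For mean-zero $h$, therefore, $\sum|\langle h,\theta_n\rangle|^2$ is comparable to $\|h\|^2$. Also $\sum e_n|\langle h,\theta_n\rangle|^2=\|\nabla h\|^2$.

The formula $u\theta_n=-g\int_0^\infty e^{-te_n}Qe^{-tL}(\varphi^2\theta_n)\,dt$ and (3.2) now give
$$\|u(x,\cdot)\|\le C\int_0^\infty e^{-te_1}(1+t^{-3/4})\,dt<\infty.$$

*Step 2: one derivative.* Let $D$ have kernel $D(x,z)=2\beta(z)\cdot\nabla\omega(z-x)$. It is bounded on $L^2(\nu)$, and from $H^1(\nu)$ to $L^\infty$ by the Sobolev inequality. Integration by parts gives
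$$\omega L=\tfrac g2\varphi^2-D,\qquad D+D^*=Z.\tag{3.5}$$
Since $w^\circ=u+Q\omega Q$ and $e_n\omega\theta_n=\omega L(1-2u)\theta_n$, we obtain
$$(L+e_n)w^\circ\theta_n=Q\big[-Z-(g\varphi^2-2D)u\big]\theta_n .$$
Because $Z\lesssim1/r$, the kernel in brackets has $L^2(\nu)$ norm $\lesssim1$ in its second variable. Apply the semigroup formula again, using (3.1) and $\int_0^\infty\sup_ne_n^{1/2}e^{-te_n}dt<\infty$. This gives
$$\|w(x,\cdot)\|_{H^1(\nu)}\lesssim1.\tag{3.6}$$
Here we used that $w-w^\circ$ is a sum of bounded one-body functions with bounded gradients.

Now (3.3) follows from (3.4) and $\mathcal L\omega=g\delta(x-y)-Z$. Inserting $u=w-\omega$ into $Y$ and using (3.5) and (3.6), we find
$$Y=\tfrac g2\varphi^2(x)\omega-\tfrac g2(\varphi^2(x)+\varphi^2(y))w+O(r^{-\gamma}).$$

*Step 3: pointwise bounds.* We have shown that $\mathcal Lw=-g(\varphi^2(x)+\varphi^2(y))w+O(1/r)$. By (3.2) and (3.6), $e^{-t\mathcal L}\mathcal Lw\lesssim1+t^{-3/4}$. By the spectral gap and interpolation, $e^{-t\mathcal L}$ decays exponentially on mean-zero functions in every $L^p$, $1<p<\infty$. Integration over $t$ gives $w\in L^p(\nu^2)$ for all $p<\infty$.

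Local boundedness on small balls in $\mathbb R^6$, applied to $\hat w=\varphi(x)\varphi(y)w$, yields $w\lesssim1$. Hence $\Delta\hat w\lesssim\varphi(x)\varphi(y)/r$. The local $H^2$ estimate gives the bound on $\nabla^2w$. The Newton potential gives $\nabla w\lesssim1+\log_+(1/r)$.

There is no logarithm in the direction $z=x-y$. Indeed, use a small ball centred on the diagonal. The source is even in its integration variable $z'$, so we may symmetrize the kernel of $\nabla_z(-\Delta)^{-1}$ in $z'$. After integration over the centre of mass, this kernel is bounded by $C|z|/|z'|^3$ for $|z'|>2|z|$, and by $C\sum_\pm|z\pm z'|^{-2}$ otherwise. Its integral against $1/|z'|$ is bounded.

*Step 4: the modes.* The function $(L-e_n)\sigma_n=2e_nu\theta_n$ is bounded. By (3.1), we can compare $|\sigma_n|$ with $C\varphi^{-\delta}$ outside a large ball, where $U-\mu>e_n$. This gives $\sigma_n\lesssim1$. Interior estimates on small balls give the remaining bounds. ∎

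## 4. A reference potential and its correlations

Let $r_0=R_0/N$, where $R_0$ is a large multiple of $a$. Let $\omega_N$ be $\omega$ convolved with a fixed smooth radial probability density, rescaled to have support in $B_{r_0}$. Define
$$f=1-\omega_N/N\ge\tfrac12,\qquad N^2V(N\cdot)=2\Delta f/f.$$
This $V$ is smooth, independent of $N$, satisfies (V), and has scattering length $a$. **We use this potential from now on.**

### 4.1 Pairs

Put $q=N\log f+\omega$. Then
$$|q|\le\frac C{Nr\rho},\qquad|\nabla q|\le\frac C{Nr^2\rho},\qquad\|\nabla q\|_{L^{6/5}(\mathbb R^3)}\le CN^{-1/2}.\tag{4.1}$$
Define the degenerate kernel
$$u_N=u+q^\circ=N\log f(x-y)+w_N,\qquad w_N=w+\kappa(x)+\kappa(y),$$
where $\kappa=-q*\varphi^2+\text{const}$ is $O(1/N)$ together with two derivatives. Set
$$b_{ij}=\nabla_1u_N(x_i,x_j),\qquad b^0_{ij}=N\nabla\log f(x_i-x_j),\qquad T=-2\sum_{\rm cyc}b_{12}\cdot b_{13}.$$
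Define $T_0$ and $T_*$ in the same way from $b^0$ and $-\nabla\omega$. Define $Y_N$ as $Y$, with $u_N$ in place of $u$. Then $b\lesssim r^{-2}$, $Y_N\lesssim1/r$, and $T^\circ=T+2\sum_{i<j}Y_N(x_i,x_j)$. Moreover,
$$|T_0|\le\frac C{mB^3},\qquad|T_0-T_*|\le\frac{C(Nr_-)^{-1/2}}{r_-r_+^3},\qquad T^\circ=T_0+O_2(1).\tag{4.2}$$
For the first two bounds, when $r_-=r_{12}$, combine two terms into $b^0_{12}\cdot(b^0_{13}-b^0_{23})$. For the third, the mixed terms in $T-T_0$ combine into
$$b_{12}^0\cdot\big(\nabla_1w_N(x_1,x_3)-\nabla_1w_N(x_2,x_3)\big),$$
and $\nabla^2w_N=O_2(1)$ gains a factor $r_{12}$.

We will also use
$$Y_N-Y=O_2(N^{-1/2}),\qquad Y_N-Y=-\tfrac g2(\varphi^2(x)+\varphi^2(y))q+Y',\quad Y'/r=O_1(1/N).\tag{4.3}$$
The first statement follows from (4.1) and the Hardy–Littlewood–Sobolev inequality. That inequality also places the term quadratic in $\nabla q$ in $Y'$. Terms with $\nabla\kappa$ are $O(1/N)$. In the two remaining terms, integrate by parts to get $\int q(z-x)L_zu(z,y)\nu(dz)$ and its transpose, and use
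$$L_zu(z,y)=-\tfrac g2\delta(z-y)+O(|z-y|^{-2})+O_2(1).$$

### 4.2 Triples

We identify translation-invariant functions of three points with functions on $\mathbb R^6$. Let $y_*=-(-\Delta)^{-1}T_*$, which is homogeneous of degree $-2$.

**Lemma 4.** *For $R_0$ large there is a symmetric, translation-invariant function $y$ of three points such that*
$$-\Delta y-\frac2N\sum_{i\ne j}b^0_{ij}\cdot\nabla_iy-N^{-2}|\nabla y|^2+T_0=0.\tag{4.4}$$
*It satisfies*
$$|y|\le CB^{-2},\qquad|\nabla y|\le Cm^{-\gamma}B^{-3+\gamma},\qquad\|\nabla y(\cdot+h)-\nabla y\|_{L^2(\mathbb R^6)}\le C(N|h|)^{1/4},$$
$$|\nabla y_*|\le Cr_-^{-\gamma}r_+^{-3+\gamma},\qquad|\nabla(y-y_*)|\le C(Nr_-)^{-1/2}r_-^{-\gamma}r_+^{-3+\gamma}.$$

**Proof.** For $1<p<3$, $s\ge0$ and $p+s<6$, we have in $\mathbb R^6$
$$|\cdot|^{-5}*(m^{-p}B^{-s})\le Cm^{1-p}B^{-s},\qquad|\cdot|^{-4}*(m^{-1-\gamma}B^{-3+\gamma})\le CB^{-2}.\tag{4.5}$$
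This holds with any regularization length in place of $1/N$, including zero. To prove the first bound, consider the region where the values of $B$ at the two points are comparable. Integrating along each collision plane leaves the three-dimensional convolution $|z|^{-2}*\rho^{-p}\le C\rho^{1-p}$. The other regions contribute $CB^{1-p-s}$. The second bound follows from the same splitting.

Rescale lengths so that $r_0=1$, and put $\epsilon=a/R_0$. In these units, with regularization length one, the equation for $\tilde y=y/N^2$ has drift at most $C\epsilon m^{-2}$ and source at most $C\epsilon^2m^{-1}B^{-3}$. By (4.5), the integral equation for $\nabla\tilde y$ is a contraction on the vector fields bounded by $C\epsilon^2m^{-\gamma}B^{-3+\gamma}$, if $\epsilon$ is small. This gives existence, symmetry and the first two bounds.

In these units $|\Delta\tilde y|\le Cm^{-1-\gamma}B^{-3+\gamma}\in L^{8/5}(\mathbb R^6)$. Hence $\nabla\tilde y\in\dot H^{1/4}$, which gives the third bound.

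In the original units, (4.2) and (4.4) give
$$|\Delta(y-y_*)|\le CN^{-1/2}r_-^{-3/2-\gamma}r_+^{-3+\gamma}.$$
The last two bounds follow from (4.5). ∎

Put $c_{123}=\nabla_1y^\circ=Q_2Q_3\nabla_1y$. Then
$$c=\nabla_1y+O(m^{-\gamma}),\qquad c\lesssim m^{-\gamma}B^{-3+\gamma}.\tag{4.6}$$
Take the $L^s$ norm in any one variable, the other two being at regularized distance $\rho$. Then
$$\|c\|_{L^s}\lesssim\rho^{-3+3/s},\qquad 6/5\le s\le2.\tag{4.7}$$
This also holds with a small weight $\varphi^{-\delta}$ in the integrated variable.

## 5. The Jastrow weight

Let $\mathbb E$ denote integration against $\nu^N$, and define
$$S_2=N^{-1}\sum_{i<j}u_N(x_i,x_j),\qquad S_3=N^{-2}\sum_{i<j<k}y^\circ(x_i,x_j,x_k),\qquad\Gamma=e^{2\tau_N(S_2)}.$$
Here $\tau_N$ is smooth and nondecreasing, equals the identity on $(-\infty,\log N]$, is at most $\log N+1$, and has uniformly bounded first and second derivatives.

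An event is *negligible* if its probability is $O(N^{-n})$ for every $n$. Every integrand below is a product of at most two functions whose $L^{5/2}$ norms are bounded by a fixed power of $N$; the worst unregularized singularity is $1/r$. By Hölder's inequality, negligible events therefore contribute $O(N^{-n})$ for all $n$, and we omit these errors.

The results of this section also hold when a fixed number of variables is deleted.

**Sums over particles.** Write $\sum^{\ne}h$ for the sum of $h(x_{i_1},\dots,x_{i_k})$ over distinct indices. We say $\Theta=\mathcal O(t)$ if $\Theta$ is a finite sum of terms $N^{-k/2}\sum^{\ne}h_k$, with $k\ge0$ and $h_k=O_2(t)$ degenerate. Inserting $1=P_i+Q_i$ gives the following rule.

> **(H)** $\sum^{\ne}h$ is a sum of components indexed by $I\subset\{1,\dots,k\}$. The component $I$ is $\mathcal O(N^{k-|I|/2}t)$ if $\prod_{i\notin I}P_i\,h=O_2(t)$. It vanishes unless $I$ contains every variable in which $h$ has mean zero.

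By (H), the class $\mathcal O(t)$ is preserved by multiplication with $X(h)=N^{-1/2}\sum_ih(x_i)$, whenever $h\lesssim1$ has mean zero.

**Removing particles.** Fix $k$. Let $\Gamma'$ be $\Gamma$ with $x_1,\dots,x_k$ deleted, and put
$$\xi(x)=N^{-1}\sum_{l>k}u_N(x,x_l),\qquad j_i=\min(e^{2\xi(x_i)}-1,1),\qquad t_{il}=\min(e^{2u_N(x_i,x_l)/N}-1,1).$$
Then $|j_i|,|t_{il}|\le1$, and
$$|j_i|\le C|\xi(x_i)|,\qquad |j_i-2\xi(x_i)|\le C\xi(x_i)^2,\qquad t_{il}=f(x_i-x_l)^2-1+O(1/N)\lesssim\frac1{N\rho_{il}}.$$

**Lemma 5.**

(a) *We have $\mathbb E\Gamma\ge c$ and $\|\Gamma\|_p\le C_p$ for all $p<\infty$. Outside a negligible event, $S_2\le\log N$ and*
$$\Gamma=\Gamma'\prod_{i\le k}(1+j_i)\prod_{i<l\le k}(1+t_{il}).\tag{5.1}$$

(b) *Let $h(x_1,\dots,x_k)$ have mean zero in each variable of a set $I$. For $3/2<s\le2$ and $\delta>0$,*
$$|\mathbb E\Gamma h|\le C_{s,\delta}N^{-|I|/2}\int\|h\|_{L^s(\nu^I)}\prod_{i\notin I}\varphi(x_i)^{-\delta}\nu(dx_i).$$

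(c) *If $\Theta=\mathcal O(t)$, then $\mathbb E\Gamma\Theta^2\le Ct^2$.*

**Proof.** (a) Recall that $u_N=(N\log f+w)^\circ$. We split it into four parts.

1. Let $u^{(1)}$ be a finite spectral truncation of $u$ with $\|u-u^{(1)}\|_2<\delta$. It is bounded and nonpositive as an operator, so it contributes at most $C_\delta$ to $S_2$.
2. The part $(N\log f\cdot1_{r<N^{-1/2}})^\circ$ is at most $C/N$ pointwise, so it contributes at most $C$.
3. The part $(w1_{|w|>N^{1/4}})^\circ$ has $L^2$ norm $O(N^{-n})$ for every $n$.
4. For large $N$, the remainder $h$ satisfies $\|h\|_2\le2\delta$, $\|h\|_\infty\le CN^{1/2}$ and $\sup_x\|h(x,\cdot)\|_2\le CN^{1/4}$.

Apply (Q3) to $h/N$. Since $\delta$ is arbitrary,
$$\mathbb P(S_2>t)\le C_n(e^{-nt}+N^{-n})\quad\text{for all }n.$$
This bounds $\|\Gamma\|_p$ and shows that $\{S_2>\log N\}$ is negligible. The lower bound on $\mathbb E\Gamma$ follows from $\|S_2\|_2\le C$.

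The same splitting and Bernstein's inequality show that $\{e^{2\xi(x_i)}>2\}$ is negligible. So is $\{e^{2u_N(x_i,x_l)/N}>2\}$, because $u_N\le w_N\lesssim1$. When no cap is active, (5.1) is an identity.

(b) Expand (5.1). A term vanishes unless every variable in $I$ occurs in one of its factors. In each surviving term, keep a minimal collection of factors covering $I$, and bound the others by one. Each retained factor has a variable in $I$ that occurs in no other retained factor. Apply Hölder's inequality with the conjugate exponent $s'\in[2,3)$, integrating these variables first.

A factor $t_{il}$ covers at most two variables, and its $L^{s'}$ norm in either one is $\lesssim1/N$. A factor $j_i$ contributes $C\|\xi\|_{L^{s'}(\nu)}$. This random variable has $L^p$ norm at most $C_pN^{-1/2}$ for all $p$, by the Marcinkiewicz–Zygmund inequality in the type 2 space $L^{s'}$, since $\|u_N(\cdot,x)\|_{s'}\lesssim1$. Now use (a) for $\Gamma'$.

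(c) Expand the square of $N^{-k/2}\sum^{\ne}h_k$. Terms sharing $l$ indices have total coefficient $O(N^{k-l})$, and have mean zero in the $2(k-l)$ unshared variables. Apply (b) with $s=2$. ∎

Odd moments gain a further factor $N^{-1/2}$.

**Lemma 6.** *With expectations taken over the variables of $\Gamma'$,*
$$\mathbb E\Gamma'j_1\lesssim N^{-1},\qquad\mathbb E\Gamma'|j_1j_2|\lesssim N^{-1},\qquad\mathbb E\Gamma'j_1j_2j_3\lesssim N^{-2}r_-^{-\gamma}.$$

**Proof.** Let $\mathcal K_z$ be the class of mean-zero functions $h$ with $h(x)\lesssim(|x-z|+1/N)^{-1}$, weights in $z$ being allowed. Put $\xi_h=N^{-1}\sum_lh(x_l)$. Since $h^2=O_2(N^{1/2})$, rule (H) gives $\xi_h^2=\mathcal O(1/N)$. Hence
$$\mathbb E\Gamma\xi_h^4\lesssim N^{-2}.\tag{5.2}$$

We prove $\mathbb E\Gamma\xi_h\Pi\lesssim\epsilon$ in two successive cases:

1. $\Pi=1$ and $\epsilon=1/N$.
2. $\Pi=\xi_{h_2}\xi_{h_3}$ with $h_i\in\mathcal K_{z_i}$, and $\epsilon=N^{-2}|z_2-z_3|^{-\gamma}$.

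Let primes now denote deletion of $x_1$. By symmetry and (5.1),
$$\mathbb E\Gamma\xi_h\Pi=\mathbb E\Gamma'(1+j_1)h(x_1)\Pi.$$
Replacing $\Pi$ by $\Pi'$ costs $O(\epsilon)$. Indeed, in the second case the errors are bounded by $CN^{-2}\int|hh_2h_3|\,d\nu\lesssim\epsilon$, or are of the form
$$N^{-1}\mathbb E\Gamma'(1+j_1)(hh_2)(x_1)\,\xi'_{h_3}.$$
The latter are $O(N^{-2})$ by the first case and (5.2).

Next use that $h$ has mean zero, and replace $j_1$ by $2\xi(x_1)$ using (5.2). This gives $2\mathbb E\Gamma'\xi'_{u_Nh}\Pi'+O(\epsilon)$. Restoring $x_1$ produces errors of the same types. Thus
$$\mathbb E\Gamma\,\xi_{(1-2u_N)h}\,\Pi\lesssim\epsilon.$$
For large $N$ we have $1-2u_N\ge\frac12$, because $u\le0$ and $u_N\to u$ in Hilbert–Schmidt norm. The inverse $1+2u_N(1-2u_N)^{-1}$ preserves $\mathcal K_z$. This proves the claim.

Finally take the functions $u_N(x_i,\cdot)$, expand each $j_i$, and use (5.2). ∎

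In particular $\mathbb E\Gamma'=\mathbb E\Gamma+O(1/N)$. For functions $h$ of one, two and three points, respectively,
$$\frac{\mathbb E\Gamma h}{\mathbb E\Gamma}=\int h\,\big(1+O(\tfrac1N)\big)d\nu,\qquad\int h\,\big(f^2+O(\tfrac1N)\big)d\nu^2,\qquad\int h\,\big(1+O(\tfrac1{Nm})\big)d\nu^3.\tag{5.3}$$

## 6. Quasimodes and the proof of (1.3)

### 6.1 The local energy

Let $W=e^{-S_2}(H_N-N\mu)e^{S_2}$, computed as a differential expression. The scattering equation, (3.3), and $T^\circ=T+2\sum Y_N$ give the exact identity
$$W=-\frac g2(N-1)I_4-\frac gN\sum_i\varphi^2(x_i)+\frac1N\sum_{i<j}R(x_i,x_j)+\frac1{N^2}\sum_{i<j<k}T^\circ,\tag{6.1}$$
where
$$R=R_1-\frac{|\nabla w_N|^2}N+2(Y-Y_N)+\frac4NY_N+L\kappa(x)+L\kappa(y),$$
$$R_1=\frac2f(\beta(x)-\beta(y))\cdot\nabla\omega_N-Z+\frac2{Nf}\nabla\omega_N\cdot(\nabla_1-\nabla_2)w_N .$$
Here $\nabla w_N$ is the gradient in both variables. Since $\omega_N=\omega$ for $r>r_0$, Lemma 3 gives $R_1\lesssim1/(Nr\rho)$. The kernels $Y$ and $Y_N$ are degenerate. With (4.3), it follows that
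$$R=O_2(N^{-1/2}),\qquad R=O_1(1/N),\qquad P_2R=O_2(1/N).\tag{6.2}$$

The local energy of $e^{S_2+S_3}$ is
$$\widetilde W=W+\mathcal LS_3-2\nabla S_2\cdot\nabla S_3-|\nabla S_3|^2.$$

**Lemma 7.** $\widetilde W-\mathbb E\widetilde W=\mathcal O(N^{-1/2})$.

**Proof.** Rule (H) and (6.2) cover the one- and two-body terms in (6.1). Furthermore,
$$2\nabla S_2\cdot\nabla S_3=N^{-3}\Big(2\sum\nolimits^{\ne}b_{12}\cdot c_{123}+\sum\nolimits^{\ne}b_{14}\cdot c_{123}\Big),$$
$$|\nabla S_3|^2=N^{-4}\Big(\tfrac12\sum\nolimits^{\ne}|c_{123}|^2+\sum\nolimits^{\ne}c_{123}\cdot c_{124}+\tfrac14\sum\nolimits^{\ne}c_{123}\cdot c_{145}\Big).\tag{6.3}$$
We check the nonconstant components using (H).

*Three variables, $|I|=3$.* These components add up to $N^{-2}\sum_{i<j<k}h^\circ$, where
$$h=T^\circ+\mathcal Ly-\frac2N\sum_{i\neq j}b_{ij}\cdot\nabla_iy^\circ-N^{-2}|\nabla y^\circ|^2.$$
Subtract (4.4). By translation invariance of $y$,
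$$\sum_i\beta(x_i)\cdot\nabla_iy=\sum_i(\beta(x_i)-\beta(x_1))\cdot\nabla_iy\lesssim m^{-\gamma}B^{-2+\gamma}=O_2(1).$$
All other differences are $O_2(1)$ by (4.2) and (4.6). So $h=O_2(1)$, as required.

*Three variables, $|I|\le2$.* Both $b_{12}\cdot c_{123}$ and $|c_{123}|^2/N$ are $\lesssim\rho^{-2}=O_2(N^{1/2})$ after one integration, and $\lesssim1$ after two. For the first kernel, integration over $x_3$ gives zero. With the prefactor $N^{-3}$, these bounds suffice.

*The kernel $b_{14}\cdot c_{123}$.* It has mean zero in $x_2,x_3,x_4$. Its $P_1$ projection is $O_2(1)$, by the Hardy–Littlewood–Sobolev inequality and (4.7) with $s=6/5$. For $|I|=4$, symmetrize in $x_1,x_4$. This gives
$$b^0_{14}\cdot(c_{123}-c_{423})+O_2(\sqrt{\log N})=O_2(N^{1/2}),$$
by Lemma 4 and $\int\rho^{-4}(Nr)^{1/2}d^3z\le CN$. Both components are therefore $\mathcal O(N^{-1/2})$.

*The kernel $c_{123}\cdot c_{124}$.* It has mean zero in $x_3,x_4$. By (4.7), its $L^2$ norm in these variables is $\lesssim\rho_{12}^{-3}$. So the kernel is $O_2(N^{3/2})$, and its proper projections are $O_2(\log N)$. With the prefactor $N^{-4}$, this suffices.

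*The kernel $c_{123}\cdot c_{145}$.* It is $O_2(\log N)$ and has mean zero in four variables. It contributes $\mathcal O((\log N)/N)$. ∎

### 6.2 The trial state

For every $n$ there is a constant $K$ such that
$$\mathbb P(|S_3|>K)\le CN^{-n}.\tag{6.4}$$
To prove this, split $y$ at $r_+=r_1:=N^{-9/10}$. By (Q3), the far part of $S_3$ has $L^p$ norm at most $C_pN^{-1/5}$ for every $p$.

The near part of $y$ is bounded by $CN^2$. After one integration it is bounded by $Cr_11_{r<r_1}$, and after two by $Cr_1^4$. So the near part of $S_3$ is bounded whenever the number of pairs closer than $r_1$ is bounded. If there are sufficiently many such pairs, they contain a forest with $l$ edges. This has probability at most $C_l(N^2r_1^3)^l=C_lN^{-7l/10}$, which proves (6.4).

Let $\tau$ be a smooth function, bounded together with its derivatives, that equals the identity on $[-K,K]$. Define
$$G=e^{\tau_N(S_2)+\tau(S_3)},\qquad\bar E=N\mu+\mathbb E\widetilde W.$$
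Then $G$ lies in the domain of $H_N$, and $G^2$ is comparable to $\Gamma$. Choose $n$ in (6.4) large. By Hölder's inequality, the event where a cap is active then contributes $O(N^{-2})$ to all norms and expectations below. Lemmas 7 and 5(c) give
$$\|(H_N-\bar E)G\|\le CN^{-1/2}.\tag{6.5}$$
Since $\|S_2\|_2\le C$, we also have
$$\lim_{t\to\infty}\sup_N\mathbb P(G<1/t)=0.\tag{6.6}$$

### 6.3 The quasimode belongs to the ground state

Let $\Phi_0=\Psi_0/\varphi^{\otimes N}\ge0$. We claim that $\mathbb EG\Phi_0\ge c>0$.

In (Q2), both $(\xi_N)$ and $(\eta_N)$ are relatively compact. Along a subsequence where they converge, $B_N$ converges on finite-particle vectors to the usual quadratic generator. These vectors form a core for it, so $e^{B_N}$ converges strongly. Hence every subsequence has a further subsequence along which $(\alpha_k)_k$ converges to a unit vector.

Along such a subsequence there are $k$ and a bounded degenerate $h$ for which $\Theta=N^{-k/2}\sum^{\ne}h$ satisfies $|\mathbb E\Theta\Phi_0|\ge c$. Also $\|\Theta\|_4\le C$. By positivity of $\Phi_0$,
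$$c\le t^2\,\mathbb EG\Phi_0+C\,\mathbb P\big(|\Theta|>t\text{ or }G<1/t\big)^{1/4}.$$
Taking $t$ large and using (6.6) proves the claim.

Testing (6.5) against $\Phi_0$ now gives $\lambda_0=\bar E+O(N^{-1/2})$. By (Q1), $\lambda_1-\lambda_0\ge c$. Temple's inequality yields
$$\lambda_0=\frac{\langle G,H_NG\rangle}{\|G\|^2}+O(1/N).\tag{6.7}$$

### 6.4 Excited states

Let $X_l=X(\sigma_l)$. Then
$$\nabla X_l\cdot\nabla X_n=e_l\delta_{ln}+\mathcal O(N^{-1/2}),\qquad\mathcal LX_l-2\nabla(S_2+S_3)\cdot\nabla X_l=e_lX_l+\mathcal O(N^{-1/2}).\tag{6.8}$$
The first identity follows directly from Lemma 3 and (H). For the second, write
$$\nabla S_2\cdot\nabla X_l=N^{-3/2}\sum\nolimits^{\ne}b_{12}\cdot\nabla\sigma_l(x_1).$$
The one-body component is $X(uL\sigma_l)+\mathcal O(1/N)$. The symmetrized kernel is $O_2(1)$ by the Hölder bound on $\nabla\sigma_l$. Next, $\nabla S_3\cdot\nabla X_l=\mathcal O(N^{-1/2})$, since $c=O_2(\sqrt{\log N})$ and $P_1|c|=O_2(1)$. Now use $(1-2u)L\sigma_l=e_l\sigma_l$.

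Let $\Pi=\prod_l\mathrm{He}_{n_l}(X_l)$ be a finite product of Hermite polynomials, where $-\mathrm{He}_n''+x\mathrm{He}_n'=n\mathrm{He}_n$. Put $\varepsilon=\sum n_le_l$. The chain rule, (6.8), and Lemmas 7 and 5(c) give
$$\|(H_N-\bar E-\varepsilon)G\Pi\|\le CN^{-1/2}.$$

Under $\nu^N$, any finite family of the $X_l$ converges in law to a nondegenerate Gaussian vector. Together with (6.6), this gives $\|G\Pi\|\ge c$ uniformly on the unit sphere of any fixed finite-dimensional space of polynomials.

Thus, if $\varepsilon$ occurs $d$ times among the $\varepsilon_j$, at least $d$ eigenvalues lie within $CN^{-1/2}$ of $\lambda_0+\varepsilon$. Their indices are determined by (Q1). This proves (1.3) for the reference potential.

## 7. Proof of (1.1)

Write $\langle\Theta\rangle=\mathbb E\Gamma\Theta/\mathbb E\Gamma$. We have $|G^2-\Gamma|\le C\Gamma|S_3|$ and $S_3=\mathcal O(N^{-1/2})$. By Lemma 7 and Cauchy–Schwarz, replacing the weight $G^2$ by $\Gamma$ in (6.7) costs $O(1/N)$. Integration by parts shows that $\langle\mathcal LS_3-2\nabla S_2\cdot\nabla S_3\rangle$ vanishes up to a negligible error. Therefore
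$$\lambda_0=N\mu+\langle W\rangle-\langle|\nabla S_3|^2\rangle+O(1/N).\tag{7.1}$$

By (5.3), $N\mu$ and the first two terms of (6.1) give $Ne_{\rm GP}-4\pi aI_4+O(1/N)$. Below, $\approx$ denotes equality up to $O(1/N)$, and
$$\ell_N=a^4I_6\,\frac{\log N}N.$$

### 7.1 The two-body term

By (5.3) and (6.2), this term contributes $\frac N2\int Rf^2d\nu^2+O(1/N)$. In the mean-zero parts of $R$ we may replace $f^2$ by $f^2-1$, and
$$N(1-f^2)=2\omega+O_2(N^{-1/2}).$$
So the terms with $Y_N/N$ and $L\kappa$ contribute $O(1/N)$.

For $r>r_0$ we have $q=-\omega^2/(2N)+O(N^{-2}r^{-3})$. By (4.3),
$$N\int(Y-Y_N)f^2d\nu^2\approx2\int(Y_N-Y)\omega\,d\nu^2\approx-2g\int\varphi^2(x)\,q\,\omega\,d\nu^2\approx32\pi^2\ell_N.\tag{7.2}$$

Next put
$$\Xi=Z\omega+2\nabla\omega\cdot(\nabla_1-\nabla_2)w\lesssim r^{-2}.$$
Replacing $w_N$ by $w$ costs $O(1/N)$, as does the region $r<r_0$. After this replacement, $R_1=\Xi/(Nf)$ for $r>r_0$. Hence
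$$\frac N2\int\Big(R_1-\frac{|\nabla w_N|^2}N\Big)f^2d\nu^2\approx\frac12\int(\Xi-|\nabla w|^2)\,d\nu^2-\frac1{2N}\int_{r>r_0}\Xi\,\omega\,d\nu^2.\tag{7.3}$$

Let $p(z)=\int\varphi^2(x)\varphi^2(x-z)dx$. This function is even and $C^4$, with $p(0)=I_4$. Its gradient is the integral of $(\beta(x)-\beta(y))\varphi^2(x)\varphi^2(y)$ at fixed $z=x-y$. We have
$$\tfrac12(\Xi-|\nabla w|^2)=\tfrac12Z\omega+|\nabla\omega|^2-\tfrac12(|\nabla_1u|^2+|\nabla_2u|^2).$$
Over $r>\epsilon$, the first two terms on the right integrate to
$$\int_{|z|>\epsilon}\operatorname{div}(p\,\omega\nabla\omega)=4\pi a^2I_4/\epsilon+O(\epsilon).$$
So the limit (1.2) exists and equals the first term on the right of (7.3).

The second term is $(a^2/N)\int_{r_0}^\infty J(s)s^{-3}ds$, where
$$J(s)=\int_{|z|=s}\!dS(z)\int dX\ \frac z{|z|}\cdot\big[(\beta(x)-\beta(y))\omega+(\nabla_1-\nabla_2)w\big]\varphi^2(x)\varphi^2(y)$$
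and $X=(x+y)/2$. For $s\le1$, the first summand gives $\frac{4\pi}3a\,\Delta p(0)s^2+O(s^4)$. By the divergence theorem and Lemma 3, the second gives
$$-\int_{r<s}\mathcal Lw\,d\nu^2=-\tfrac{4\pi}3a\,\Delta p(0)s^2-16\pi^2a^2I_6s^2+O(s^{3-\gamma}).$$
The terms with $\Delta p(0)$ cancel, so the second term in (7.3) is $\approx-16\pi^2\ell_N$. With (7.2),
$$\Big\langle\frac1N\sum_{i<j}R\Big\rangle\approx E_{\rm Bog}+16\pi^2\ell_N.\tag{7.4}$$

### 7.2 The three-body terms

Let $h$ be translation invariant, homogeneous of degree $-6$, and integrable on spheres. Put
$$[h]=\int_{1<r_+<e}h(0,x_2,x_3)\,dx_2dx_3.$$
Since $\varphi^2$ is Lipschitz,
$$\int_{r_+>1/N}h\,d\nu^3=I_6[h]\log N+O(1).\tag{7.5}$$
The value of $[h]$ is unchanged if $r_+$ is replaced by $r_{12}$. It vanishes on divergences of homogeneous fields, so we may integrate by parts inside $[\,\cdot\,]$.

Insert (5.1), with $k=3$, into $\frac N6\langle T^\circ\rangle$. Only terms involving all three variables survive. Group them by the number of factors $t_{il}$, and use Lemma 6.

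* The term with no such factor is $O(N^{-2}r_-^{-\gamma})$.
* The terms with one factor are $O(N^{-2}/m)$.
* The term with three factors is $O(N^{-3}m^{-1}B^{-2})$.

By (4.2), each of these contributes $O(1/N)$.

In the terms with two factors, we may replace $T^\circ$ by $T_0$ and $t_{il}$ by $f^2-1$, at the same cost. The region $r_+<1/N$ also contributes $O(1/N)$. On its complement, replace $T_0$ by $T_*$ and $N(1-f^2)$ by $2\omega$. The error is at most
$$\frac CN\int_{r_+>1/N}(Nr_-)^{-1/2}r_-^{-2}r_+^{-4}\,d\nu^3\le\frac CN.$$
With $F=\sum_{\rm cyc}\omega_{12}\omega_{13}$, (7.5) gives
$$\Big\langle N^{-2}\sum_{i<j<k}T^\circ\Big\rangle\approx\frac46\,[T_*F]\,I_6\frac{\log N}N.\tag{7.6}$$

Now consider (6.3). Apply Lemma 5(b) with $s=5/3$ to its four- and five-variable terms. They contribute $O(1/N)$, since (4.7) gives
$$\|c(x_1,x_2,\cdot)\|_{5/3}^2\lesssim\rho_{12}^{-12/5},\qquad\|c(x_1,\cdot,\cdot)\|_{5/3}\lesssim1.$$
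For the remaining term use (5.3), (4.6), Lemma 4 and (7.5):
$$\langle|\nabla S_3|^2\rangle\approx\frac1{6N}\int|\nabla y|^2d\nu^3\approx\frac16\big[|\nabla y_*|^2\big]I_6\frac{\log N}N=-\frac16[T_*y_*]\,I_6\frac{\log N}N.\tag{7.7}$$

### 7.3 The coefficient

By scaling, take $a=1$. With $r=r_{12}$ and $s=|x_3-\frac12(x_1+x_2)|$, let
$$\chi_{12}=\frac4{\pi rs}\arctan\frac{2s}{\sqrt3\,r}.$$
This function is familiar from three-body scattering; see [Tan]. On translation-invariant functions, $\Delta=2\Delta_{\mathbf r}+\frac32\Delta_{\mathbf s}$ in the corresponding Jacobi vectors. Direct differentiation gives
$$-\Delta\chi_{12}=16\pi\,\delta(x_1-x_2)\,\omega_{13},\qquad-\Delta F=T_*+16\pi\sum_{\rm cyc}\delta(x_1-x_2)\,\omega_{13}.$$
A harmonic distribution that is homogeneous of degree $-2$ vanishes. Hence
$$y_*=\chi_{12}+\chi_{13}+\chi_{23}-F.$$

At $x_1=x_2$ and $r_{13}=1$, we find $\chi_{12}-F\to-1-2\sqrt3/\pi$ and $\chi_{13}=\chi_{23}=4/3$. Therefore
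$$[T_*\chi_{12}]=[y_*\Delta\chi_{12}]=-64\pi^2\Big(\frac53-\frac{2\sqrt3}\pi\Big).$$

To compute $[T_*\omega_{12}\omega_{13}]$, fix $x_1,x_2$ and integrate over $x_3$ in large balls. The limits are
$$\int(\nabla_1\omega_{12}\cdot\nabla_1\omega_{13})\,\omega_{13}=0,\qquad\int(\nabla_2\omega_{12}\cdot\nabla_2\omega_{23})\,\omega_{13}=\int(\nabla_3\omega_{13}\cdot\nabla_3\omega_{23})\,\omega_{13}=\frac{2\pi}{r^2}.$$
The first integral vanishes by symmetry. The second uses $\int(\nabla_2\omega_{23})\,\omega_{13}\,dx_3=-2\pi\nabla_2r$. The third follows by integrating $\frac12\nabla_3(\omega_{13}^2)\cdot\nabla_3\omega_{23}$ by parts. Thus $[T_*\omega_{12}\omega_{13}]=-32\pi^2$.

By (7.1), (7.4), (7.6) and (7.7), the coefficient of $\ell_N$ in $\lambda_0$ is
$$\begin{aligned}16\pi^2+\tfrac16\big[T_*(4F+y_*)\big]&=16\pi^2+\tfrac32[T_*\omega_{12}\omega_{13}]+\tfrac12[T_*\chi_{12}]\\&=16\pi^2-48\pi^2-\tfrac{160}3\pi^2+64\sqrt3\,\pi\\&=-64\pi\Big(\frac{4\pi}3-\sqrt3\Big).\end{aligned}$$
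This agrees with the coefficient found on the torus in [COSS], a result that was not used in the derivation.

We have proved (1.1) and (1.3) for the reference potential. Theorem 2 transfers them to every potential satisfying (V) with scattering length $a$. This proves Theorem 1. ∎

## References

* **[BBCOS]** G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, *The Lee–Huang–Yang energy for a dilute gas of hard spheres: an upper bound*, arXiv:2603.13084; *Lee–Huang–Yang energy for dilute Bose gases: an upper bound for general potentials*, arXiv:2609.25314.
* **[BBCS]** C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein, *Bogoliubov theory in the Gross–Pitaevskii limit*, Acta Math. 222 (2019).
* **[BCOPS]** G. Basti, S. Cenatiempo, A. Olgiati, G. Pasqualetti, B. Schlein, *A second order upper bound for the ground state energy of a hard-sphere gas in the Gross–Pitaevskii regime*, arXiv:2203.11917.
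* **[BSS]** C. Brennecke, B. Schlein, S. Schraven, *Bogoliubov theory for trapped bosons in the Gross–Pitaevskii regime*, arXiv:2108.11129.
* **[COSS]** C. Caraci, A. Olgiati, D. Saint Aubin, B. Schlein, *Third order corrections to the ground state energy of a Bose gas in the Gross–Pitaevskii regime*, arXiv:2311.07433.
* **[FS]** S. Fournais, J. P. Solovej, *The energy of dilute Bose gases II: the general case*, Invent. Math. 232 (2023).
* **[GLZ]** E. Giné, R. Latała, J. Zinn, *Exponential and moment inequalities for U-statistics*, arXiv:math/0003228.
* **[GS]** P. Grech, R. Seiringer, *The excitation spectrum for weakly interacting bosons in a trap*, arXiv:1205.5259.
* **[HO]** M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, *"Schrödinger inequalities" and asymptotic behavior of the electron density of atoms and molecules*, Phys. Rev. A 16 (1977).
* **[NT]** P. T. Nam, A. Triay, *Bogoliubov excitation spectrum of trapped Bose gases in the Gross–Pitaevskii regime*, arXiv:2106.11949.
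* **[RT]** L. Reichmann, A. Triay, *On the spherical symmetry and finite-range assumptions of the interaction potential in the low energy study of dilute Bose gases*, arXiv:2607.00859.
* **[Tan]** S. Tan, *Three-boson problem at low energy and implications for dilute Bose–Einstein condensates*, Phys. Rev. A 78 (2008).
* **[Wu]** T. T. Wu, *Ground state of a Bose system of hard spheres*, Phys. Rev. 115 (1959).
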